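\documentclass[letterpaper,reqno]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ab}{{\rm ab}}

\begin{document}

\title{Abelian Varieties over Maximal Abelian Extensions of Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove two related results. First, we construct abelian varieties over the algebraic closure of $\Q(s)$ that receive no non-constant map from an abelian cover of a curve of bounded genus. The degree and the ramification of the cover are arbitrary. Second, we deduce that every function field $K$ of characteristic zero and of transcendence degree at least two over $\Q$ carries a non-zero abelian variety $B$ with $B(K^{\ab})=0$. Thus the question of Frey and Jarden has a negative answer over $K$, and $K^{\ab}$ is not ample. This applies to $\Q(s,t)$, to all its finitely generated extensions, and to $\C(t)$.
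\end{abstract}

\section{Introduction}
Let $K$ be a field of characteristic zero and let $K^{\ab}$ be its maximal abelian extension. The {\it rank} of an abelian variety $A$ over an extension $L$ of $K$ is the dimension of $A(L)\otimes\Q$. If $K$ is finitely generated and $A\neq 0$, the rank is finite over every finite extension of $K$ and infinite over the algebraic closure. Frey and Jarden \cite{frey} asked, for $K=\Q$, whether it is already infinite over $K^{\ab}$. The same question can be put over any finitely generated field, and over the geometric counterpart $\C(t)$ of $\Q$.

The question belongs also to the theory of ample fields. Following Pop \cite{pop}, a field $L$ is {\it ample} if every smooth curve over $L$ with one rational point has infinitely many. Fehm and Petersen \cite{fehm} proved that non-zero abelian varieties over an ample field of characteristic zero have infinite rank. It is an open problem whether $\Q^{\ab}$ is ample. A positive answer would imply Shafarevich's conjecture on its absolute Galois group, see \cite[Question I]{bary}.

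The basic positive result is the following one. It applies in particular to elliptic curves.

\begin{theorem}[\cite{frey,rosen,petersen}]
\label{classical}
Let $K$ be a finitely generated field of characteristic zero. Let $Y$ be a smooth projective geometrically connected curve which is an abelian Galois cover of $\PP^1_K$. Then every non-zero quotient of ${\rm Jac}(Y)$ has infinite rank over $K^{\ab}$.
\end{theorem}

\noindent By a {\it function field} we mean a field which is finitely generated and transcendental over one of its subfields. Our main result shows that Theorem \ref{classical} does not extend to all abelian varieties over such fields.

\begin{theorem}
\label{main}
Let $K$ be a function field of characteristic zero whose transcendence degree over $\Q$ is at least two. Then there exists a non-zero abelian variety $B$ over $K$ such that
$$ B(K^{\ab}) \ = \ 0 \ . $$
If $K=k(t)$ with $k$ algebraically closed, one may take $\dim B=24$.
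\end{theorem}

\begin{cor}
\label{ample}
For $K$ as in Theorem $\ref{main}$, there is a smooth projective geometrically connected curve over $K$ with exactly one point over $K^{\ab}$. In particular, $K^{\ab}$ is not ample.
\end{cor}

\noindent Both questions are therefore settled for $\C(t)$, and for all finitely generated fields of characteristic zero other than number fields and function fields of curves over number fields. Our method needs one transcendental constant. It does not decide these two remaining cases, which include the original question over $\Q$.

The proof rests on a geometric statement. It provides abelian varieties to which Theorem \ref{classical} cannot be applied, even after extending the ground field.

\begin{theorem}
\label{geom}
For every $r\geq 3$ there exists an abelian variety $A_r$ of dimension $2r$ over $\overline{\Q(s)}$ with the following property. Let $k$ be an algebraically closed field containing $\overline{\Q(s)}$, and let $C$ be a smooth projective connected curve over $k$ of genus $h$, with $2h<r$. Then
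$$ A_r\big(k(C)^{\ab}\big) \ = \ A_r(k) \ . $$
Equivalently, every morphism to $A_r$ from a connected, possibly ramified, abelian cover of $C$ is constant.
\end{theorem}

\noindent The variety $A_r$ moves in a one-parameter family and has multiplication by a quartic CM field $E$. One eigenspace $W$ of $E$ on its first cohomology is flat and consists of holomorphic forms. A map to $A_r$ from an abelian cover $Y$ of $C$ embeds $W$ in the part of ${\rm H}^1(Y,\C)$ belonging to some character $\chi$. The main observation is that, if $E$ is not normal over $\Q$, then $W$ also embeds in the part belonging to $\chi^{-1}$. Wedge products of the two systems of forms descend to the family of curves $C$, where the genus leaves no room for them. Their vanishing produces a monodromy-invariant curve in a projective space, and this is impossible. Theorem \ref{main} follows by twisting $A_r$ with an icosahedral cover, which removes the constant points.

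Several parts of this argument have antecedents. Pirola \cite{pirola} proved that hyperelliptic curves in an abelian variety are rigid up to translation, and deduced that a very general abelian variety of dimension at least three contains none. Lu and Zuo \cite{lu} showed that the flat part of the Hodge bundle of a family of hyperelliptic curves has finite monodromy. Pirola and Torelli \cite{torelli} obtained such finiteness statements from the vanishing of wedge products of closed one-forms, in the manner of the Castelnuovo--de Franchis theorem. Section \ref{gauss} is a variant of this idea. For cyclic covers of higher degree, Catanese and Dettweiler \cite{catanese} showed that the flat part can have infinite monodromy, so the hyperelliptic statement does not carry over. Our choice of $E$ is what excludes this behaviour. Finally, Mordell--Weil groups in abelian towers of function fields with a fixed branch locus are studied in \cite{occhipinti,unramified}. In the present paper the branch locus is unrestricted.

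\section{A One-Parameter Family of Abelian Varieties}
\label{family}

\subsection{A Non-Normal CM Field}
Set
$$ E_0=\Q(\sqrt2), \qquad E=E_0(\delta), \qquad \delta^2=-(3+\sqrt2) \ . $$
The element $3+\sqrt2$ is totally positive, so $E$ is a quartic CM field. The only special property of $E$ that we need is the following.

\begin{lem}
\label{galois}
For every embedding $\sigma\colon E\to\Qb$ there exists $\gamma\in{\rm Gal}(\Qb/\Q)$ which fixes $\sigma(E)$ pointwise and inverts every root of unity.
\end{lem}

\begin{proof}
The norm of $3+\sqrt2$ is $7$, which is not a square in $E_0$. Hence $E$ is not normal over $\Q$, and
$$ \sigma(E)\cap\Q^{\ab} \ = \ \Q(\sqrt2) \ . $$
Complex conjugation on $\Q^{\ab}$ fixes this intersection. Since $\Q^{\ab}/\Q$ is Galois, it extends to an automorphism of $\sigma(E)\Q^{\ab}$ which is the identity on $\sigma(E)$. Any further extension to $\Qb$ has the required properties.
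\end{proof}

\subsection{Construction of the Family}
Fix $r\geq3$. On $V=E^r$ consider the hermitian form and the alternating form
$$ H(x,y)=x_1\bar y_1+\cdots+x_{r-1}\bar y_{r-1}+\sqrt2\,x_r\bar y_r, \qquad \psi(x,y)={\rm Tr}_{E/\Q}\big(\delta H(x,y)\big) \ . $$
Let $\sigma_\pm\colon E\to\C$ be the embeddings which send $\sqrt2$ to $\pm\sqrt2$ and $\delta$ to the upper half-plane. They give a decomposition
$$ V\otimes_\Q\R \ = \ V_+\oplus V_- $$
into complex vector spaces of dimension $r$. The form $H$ is positive definite on $V_+$ and has signature $(r-1,1)$ on $V_-$.

The negative lines $\ell\subset V_-$ form a ball $\mathbb{B}$ of dimension $r-1$. For $\ell\in\mathbb{B}$, let $J_\ell$ be multiplication by $i$ on $V_+\oplus\ell^\perp$ and by $-i$ on $\ell$. This complex structure commutes with $E$, preserves $\psi$, and satisfies $\psi(x,J_\ell x)>0$ for $x\neq0$. Therefore
\begin{equation}
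\label{torus}
(V\otimes_\Q\R,\,J_\ell)\,\big/\,\mathcal{O}_E^r
\end{equation}
is a polarized abelian variety of dimension $2r$ with an action of $\mathcal{O}_E$.

We use two standard results.
\begin{itemize}
\item[(a)] There is a torsion-free congruence subgroup $\Gamma$ of the unitary group of $H$ such that $\Gamma\backslash\mathbb{B}$ is a connected component of a fine moduli space of polarized abelian varieties with $\mathcal{O}_E$-action and level structure. This component and its universal family, whose fibers are the tori $(\ref{torus})$, are algebraic and defined over $\Qb$ \cite{shimura,kottwitz}. The component is smooth, and it is projective because $H$ is anisotropic.
\item[(b)] An arithmetic subgroup of a connected almost $\Q$-simple group with non-compact group of real points is Zariski dense. This is Borel's density theorem \cite[Theorem 4.10]{platonov}.
\end{itemize}

\begin{dfn}
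Let $S\subset\Gamma\backslash\mathbb{B}$ be a smooth curve cut out by general very ample divisors defined over $\Qb$. Let $\mathcal{A}\to S$ be the restriction of the universal family. Identify an algebraic closure of $\Qb(S)$ with $\overline{\Q(s)}$. We denote by $A_r$ the resulting geometric generic fiber of $\mathcal{A}$.
\end{dfn}

\noindent The action of $E$ splits the local system formed by the spaces ${\rm H}^1(\mathcal{A}_s,\C)$ into four local systems $\mathbb{V}_\sigma$ of rank $r$, indexed by the embeddings $\sigma\colon E\to\C$. We set
$$ \mathbb{W} \ = \ \mathbb{V}_{\sigma_+} \ . $$

\begin{prop}
\label{features}
Let $T\to S_\C$ be a dominant morphism from a smooth connected complex algebraic curve.
\begin{itemize}
\item[(a)] At every point $s$ one has $\mathbb{W}_s\subset{\rm H}^{1,0}(\mathcal{A}_s)$.
\item[(b)] For each $\sigma$, the Zariski closure of the monodromy group of $\mathbb{V}_\sigma$ over $T$ contains ${\rm SL}_r(\C)$. In particular, $\mathbb{V}_\sigma$ is irreducible over $T$.
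\end{itemize}
\end{prop}

\begin{proof}
Under the identification ${\rm H}^1(\mathcal{A}_s,\C)={\rm Hom}_\Q(V,\C)$, the fiber of $\mathbb{V}_\sigma$ is the dual of $V\otimes_{E,\sigma}\C$. For $\sigma=\sigma_+$ it consists of the complex linear forms on $V_+$. These are $J_\ell$-linear for every $\ell$, which proves (a).

By the Lefschetz hyperplane theorem, $\pi_1(S_\C)$ surjects onto $\Gamma$. The image of $\pi_1(T)$ in $\pi_1(S_\C)$ has finite index. Hence its image in $\Gamma$ contains an arithmetic subgroup of $\mathbf{G}={\rm Res}_{E_0/\Q}\,{\rm SU}(H)$. This group is almost $\Q$-simple, and $\mathbf{G}(\R)={\rm SU}(r)\times{\rm SU}(r-1,1)$ is non-compact. The arithmetic subgroup is therefore Zariski dense in $\mathbf{G}$. Finally, $\mathbf{G}(\C)$ surjects onto the special linear group of each $V\otimes_{E,\sigma}\C$. This proves (b).
\end{proof}

\section{Hodge Theory and Abelian Covers}
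\label{hodge}
Let $k$ and $C$ be as in Theorem \ref{geom}. In this section and the next we assume that $A_r$ has a point over $k(C)^{\ab}$ which does not belong to $A_r(k)$, and we derive a contradiction.

\subsection{A Family of Covers}
Such a point amounts to a non-constant morphism $Y\to A_r$. Here $Y$ is a smooth projective connected curve with an action of a finite abelian group $G$, and $Y/G=C$.

These data are defined over a finitely generated extension of $\Qb(S)$. They spread out over a smooth $\Qb$-variety which dominates $S$. Extend scalars from $\Qb$ to $\C$, shrink this variety, and restrict to a curve in it which still dominates $S_\C$. We obtain:
\begin{itemize}
\item[(i)] a smooth connected complex curve $T$ with a dominant morphism $T\to S_\C$;
\item[(ii)] smooth projective families $\mathcal{Y}\to T$ and $\mathcal{C}\to T$ of connected curves, where the fibers of $\mathcal{C}$ have genus $h$, together with an action of $G$ on $\mathcal{Y}$ over $T$ with quotient $\mathcal{C}$;
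\item[(iii)] a $T$-morphism $f\colon\mathcal{Y}\to\mathcal{A}_T$ which is non-constant on every fiber.
\end{itemize}
Both the curves $\mathcal{C}_s$ and the branch points of $\mathcal{Y}_s\to\mathcal{C}_s$ are allowed to vary with $s\in T$.

\subsection{A Pair of Opposite Characters}
For a character $\chi$ of $G$, let
$$ \pi_\chi \ = \ \frac{1}{|G|}\sum_{g\in G}\chi(g)^{-1}g^* $$
be the corresponding projector. It acts on cohomology and on differential forms.

\begin{prop}
\label{pair}
There is a character $\chi$ of $G$ such that both maps
$$ \pi_\chi f^*, \ \ \pi_{\chi^{-1}}f^* \ \colon \ \mathbb{W}_s\longrightarrow{\rm H}^1(\mathcal{Y}_s,\C) $$
are injective for every $s\in T$.
\end{prop}

\begin{proof}
Fix $s$. Let $\Sigma$ be the set of pairs $(\sigma,\chi)$ for which $\pi_\chi f^*$ is non-zero on the fiber of $\mathbb{V}_\sigma$. Since $f$ is non-constant on $\mathcal{Y}_s$, it pulls back some holomorphic one-form to a non-zero one. Hence $\Sigma$ is not empty.

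The map $f^*$ and the actions of $E$ and $G$ are defined on rational cohomology. The eigenspaces are therefore defined over $\Qb\subset\C$. Letting ${\rm Gal}(\Qb/\Q)$ act on the coefficients, we see that $\Sigma$ is stable under
$$ (\sigma,\chi) \ \longmapsto \ (\gamma\circ\sigma,\ \gamma\circ\chi) \ . $$
The Galois group is transitive on the embeddings of $E$, so $\Sigma$ contains a pair $(\sigma_+,\chi)$. By Lemma \ref{galois}, it also contains $(\sigma_+,\chi^{-1})$.

The two maps in the statement are thus non-zero morphisms of local systems on $T$. Their source is irreducible by Proposition \ref{features}(b), so they are injective.
\end{proof}

\begin{rem}
This is the only use of the non-normality of $E$. If $E$ were cyclotomic, an element of the Galois group inverting $\chi$ could be forced to replace $\mathbb{W}$ by its complex conjugate, which consists of antiholomorphic forms. This is what happens in the examples of {\rm\cite{catanese}}.
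\end{rem}

\noindent We fix $\chi$ as in Proposition \ref{pair}. The case $\chi=\chi^{-1}$ is allowed.

\subsection{Closed One-Forms}
\label{forms}
Let $\Delta\subset T$ be a small disc, whose coordinate we also denote by $s$. Let $W$ be the $r$-dimensional space of flat sections of $\mathbb{W}$ over $\Delta$.

By Proposition \ref{features}(a), an element $e\in W$ is a holomorphic section of the Hodge bundle. It defines a holomorphic function $z_e$, linear on the fibers, on the total space of the vector bundle ${\rm Lie}(\mathcal{A}_\Delta/\Delta)$. Translation by a section of the period lattice changes $z_e$ by the corresponding period of $e$. This period is constant, because $e$ is flat. Hence $dz_e$ descends to a closed holomorphic one-form on the total space $\mathcal{A}_\Delta$, which restricts to $e$ on each fiber.

On the surface $\mathcal{Y}_\Delta$ we obtain closed holomorphic one-forms
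\begin{equation}
\label{alpha}
\alpha(e)=\pi_\chi f^*dz_e, \qquad \alpha'(e)=\pi_{\chi^{-1}}f^*dz_e,
\end{equation}
which depend linearly on $e\in W$.

\begin{lem}
\label{descent}
The forms $(\ref{alpha})$ have the following properties.
\begin{itemize}
\item[(a)] If $e\neq0$, then $\alpha(e)$ and $\alpha'(e)$ have non-zero restriction to every fiber $\mathcal{Y}_s$.
\item[(b)] For all $e,e'\in W$, the form $\alpha(e)\wedge\alpha'(e')$ is the pull-back of a holomorphic two-form on $\mathcal{C}_\Delta$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is Proposition \ref{pair}. The product in (b) is $G$-invariant, since the two characters are inverse to each other. It is therefore the pull-back of its trace, divided by the degree of the cover. The trace of a holomorphic form under a finite surjective map of complex manifolds is holomorphic.
\end{proof}

\noindent In particular, the two-forms in (b) have no poles along the branch divisor. For this reason the number of branch points plays no role in what follows.

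\section{A Computation with Two-Forms: Proof of Theorem \ref{geom}}

\subsection{Proportionality of the One-Forms}
Fix $s_0\in T$ and a disc $\Delta$ around it. Choose a point of $\mathcal{Y}_{s_0}$ at which $\mathcal{Y}\to\mathcal{C}$ is a local isomorphism. Let $(x,s)$ be coordinates on a small bidisc around this point. We use them on $\mathcal{C}$ as well. Write
\begin{equation}
\label{local}
\alpha=a\,dx+u\,ds, \qquad \alpha'=a'\,dx+u'\,ds,
\end{equation}
where $a,u,a',u'$ are holomorphic functions of $(x,s)$ with values in the dual space $W^\vee$.

For fixed $s$, the vectors $a(x,s)$ span $W^\vee$. Indeed, if $e$ annihilates all of them, then the restriction of $\alpha(e)$ to the connected curve $\mathcal{Y}_s$ vanishes on an open set, and hence everywhere. Lemma \ref{descent}(a) gives $e=0$. The same holds for $a'$.

\begin{prop}
\label{proportional}
The vectors $a(x,s)$ and $u(x,s)$ are linearly dependent at every point of the bidisc.
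\end{prop}

\begin{proof}
Fix $s$ and omit it from the notation. By $(\ref{local})$, one has $\alpha\wedge\alpha'=M\,dx\wedge ds$, where
\begin{equation}
\label{tensor}
M(x) \ = \ a(x)\otimes u'(x)-u(x)\otimes a'(x) \ \in \ W^\vee\otimes W^\vee \ .
\end{equation}
By Lemma \ref{descent}(b) and adjunction, each coefficient of $M(x)\,dx$ is the restriction of a holomorphic one-form on $\mathcal{C}_s$. These one-forms make up a space of dimension $h$. Consequently the values of $M$ span a space of dimension at most $h$. Choose points $x_1,\dots,x_m$, with $m\leq h$, such that the tensors $M(x_j)$ span it. Set
$$ N=\big\langle\, a(x_j),\,u(x_j) \ \big| \ 1\leq j\leq m \,\big\rangle, \qquad N'=\big\langle\, a'(x_j),\,u'(x_j) \ \big| \ 1\leq j\leq m \,\big\rangle \ . $$
Then
\begin{equation}
\label{small}
M(x)\in N\otimes N' \quad \text{for all } x \ .
\end{equation}
The spaces $N$ and $N'$ have dimension at most $2h<r$, so they are proper subspaces of $W^\vee$. Since the values of $a$ and those of $a'$ span $W^\vee$, we have $a(x)\notin N$ and $a'(x)\notin N'$ outside a discrete set of points $x$.

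Take $x$ outside this set. Choose a linear form $\mu$ on $W^\vee$ with $\mu(N)=0$ and $\mu(a(x))=1$. Applying $\mu$ to the first factor of $(\ref{tensor})$ and using $(\ref{small})$, we get
$$ u'(x)=v\,a'(x), \qquad \text{where } v=\mu(u(x)) \ . $$
It follows that
$$ M(x) \ = \ \big(v\,a(x)-u(x)\big)\otimes a'(x) \ . $$
Since $a'(x)\notin N'$, relation $(\ref{small})$ forces $u(x)=v\,a(x)$. Thus $a\wedge u$ vanishes outside a discrete set, and hence identically.
\end{proof}

\subsection{An Invariant Curve}
\label{gauss}
We write $\PP(W^\vee)$ for the space of lines in $W^\vee$. For each $s\in T$, the injection
$$ \pi_\chi f^*\colon\mathbb{W}_s\longrightarrow{\rm H}^0(\mathcal{Y}_s,\Omega^1_{\mathcal{Y}_s}) $$
defines a morphism from $\mathcal{Y}_s$ to $\PP(\mathbb{W}_s^\vee)$. Its image is not contained in a hyperplane. It is therefore an irreducible projective curve
$$ Z_s \ \subset \ \PP(\mathbb{W}_s^\vee) \ . $$
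In the coordinates $(\ref{local})$, the morphism is $x\mapsto[a(x,s)]$.

\begin{prop}
\label{parallel}
The family of curves $Z_s$ is invariant under parallel transport along $T$.
\end{prop}

\begin{proof}
It suffices to show that, in the flat trivialization over $\Delta$, one has $Z_s=Z_{s_0}$ for $s$ near $s_0$. Choose $x_0$ with $a(x_0,s_0)\neq0$. By Proposition \ref{proportional}, there is a holomorphic function $v$ near $(x_0,s_0)$ with $u=va$. The forms $\alpha(e)$ are closed, so $\partial_sa=\partial_xu$. This gives
$$ (\partial_s-v\,\partial_x)\,a \ = \ (\partial_xv)\,a \ . $$
Hence the point $[a]\in\PP(W^\vee)$ is constant along the integral curves of $\partial_s-v\,\partial_x$. For $s$ near $s_0$, the flow of this vector field carries a disc in $\mathcal{Y}_{s_0}$ onto a disc in $\mathcal{Y}_s$. The irreducible curves $Z_{s_0}$ and $Z_s$ thus have infinitely many points in common, and so they coincide.
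\end{proof}

By Proposition \ref{parallel}, the monodromy group of $\mathbb{W}$ over $T$ preserves the curve $Z_{s_0}\subset\PP^{r-1}$. So does its Zariski closure, which contains ${\rm SL}_r(\C)$ by Proposition \ref{features}(b). But ${\rm SL}_r(\C)$ is transitive on $\PP^{r-1}$, and $r-1\geq2$. This contradiction proves Theorem \ref{geom}.

\section{An Icosahedral Twist: Proof of Theorem \ref{main}}

\subsection{Algebraically Closed Constant Fields}
Let $k$ be an algebraically closed field of characteristic zero which is not algebraic over $\Q$, and fix an embedding $\overline{\Q(s)}\subset k$. Let $C$ be any smooth projective connected curve over $k$, and set $F=k(C)$.

The field $F$ has a Galois extension $L$ whose group is the alternating group $\mathfrak{A}_5$. To see this, consider the icosahedral quotient map
$$ \PP^1\longrightarrow\PP^1/\mathfrak{A}_5\simeq\PP^1 $$
and choose a non-constant map $C\to\PP^1$ which is unramified over its three branch points. The two corresponding extensions of $k(t)$ intersect in a field which is unramified everywhere, hence equal to $k(t)$. Since the first extension is Galois, they are linearly disjoint. We take $L$ to be their compositum.

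Let $h$ be the genus of $L$, and set
$$ r=\max(3,\,2h+1), \qquad A=(A_r)_k \ . $$

\begin{dfn}
Let $F'\subset L$ be the fixed field of $\mathfrak{A}_4$, which has degree five over $F$. Define
$$ B \ = \ {\rm Res}_{F'/F}(A_{F'})\,\big/\,A_F \ , $$
where ${\rm Res}$ is the Weil restriction and $A_F$ is embedded diagonally.
\end{dfn}

\noindent This is an abelian variety of dimension $8r$ over $F$. Over $L$ it becomes $A^5/A\simeq A^4$, and its descent to $F$ is given by the action of $\mathfrak{A}_5$ permuting the five factors.

\begin{prop}
\label{twist}
One has $B(F^{\ab})=0$.
\end{prop}

\begin{proof}
The group $\mathfrak{A}_5$ has no non-trivial abelian quotient. Hence $L\cap F^{\ab}=F$ and
$$ {\rm Gal}(LF^{\ab}/F^{\ab}) \ = \ \mathfrak{A}_5 \ . $$
The field $LF^{\ab}$ is abelian over $L$, so Theorem \ref{geom} gives $A(LF^{\ab})=A(k)$. The Galois group acts trivially on $A(k)$. It follows that
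$$ B(F^{\ab}) \ = \ \big(A(k)^5/A(k)\big)^{\mathfrak{A}_5} \ , $$
where $\mathfrak{A}_5$ acts only by permuting the coordinates.

Let $P\in A(k)^5$ represent an invariant class. For $g\in\mathfrak{A}_5$ one has
$$ gP-P \ = \ (c(g),\dots,c(g)) $$
with $c(g)\in A(k)$. The map $c$ is a homomorphism to an abelian group, so it vanishes. Thus $P$ is invariant. By transitivity its five coordinates are equal, and its class is zero.
\end{proof}

\noindent For $C=\PP^1$ we may take $L$ to be the icosahedral extension itself. Then $h=0$, $r=3$ and $\dim B=24$. This gives the last assertion of Theorem \ref{main}.

\subsection{Descent to the Given Field}
Let $K$ be as in Theorem \ref{main}. It is finitely generated over a subfield $k_0$, with a transcendence basis $t_1,\dots,t_n$ for some $n\geq1$. Let $k_1$ be the algebraic closure of $k_0(t_1,\dots,t_{n-1})$ in $K$. Then $K=k_1(C)$ for a smooth projective geometrically connected curve $C$ over $k_1$. Since $K$ has transcendence degree at least two over $\Q$, the field $k_1$ is not algebraic over $\Q$.

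Apply Proposition \ref{twist} with $k=\overline{k_1}$ and $F=k(C)$. The resulting abelian variety has a model $B_1$ over a finite extension $K_1$ of $K$ contained in $F$. Set
$$ B_0 \ = \ {\rm Res}_{K_1/K}\,B_1 \ . $$
This is a non-zero abelian variety over $K$. The algebra $K_1\otimes_KK^{\ab}$ is a finite product of fields $M_j$, each of which is an abelian extension of $K_1$. A compositum of $M_j$ and $F$ over $K_1$ is abelian over $F$. Hence $M_j$ embeds in $F^{\ab}$ over $K_1$, and
$$ B_0(K^{\ab}) \ = \ \prod_j B_1(M_j) \ \subset \ \prod_j B_1(F^{\ab}) \ = \ 0 \ . $$
This proves Theorem \ref{main}.

The field $K$ is infinite, so Bertini's theorem provides a smooth projective geometrically connected curve in $B_0$ which is defined over $K$ and passes through the origin. The origin is its only point over $K^{\ab}$. This proves Corollary \ref{ample}.

\end{document}
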